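\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\UW}{UW}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The Euclidean threshold in local-to-global Urysohn width estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Guth bounds the Urysohn $(n-1)$-width of a Riemannian $n$-manifold whose balls have much less than Euclidean volume. We show that any fraction $\theta<1$ of the Euclidean volume is small enough, if the bound is assumed on a long enough range of radii. Hence Gromov's sharp conjecture on the volumes of balls in large manifolds holds asymptotically, along a sequence of radii tending to infinity. At a single radius, we prove the generalized Geroch conjecture up to a factor that tends to $1$ as the dimension grows. The same method shows that every Riemannian torus has a measurable conformal metric whose universal cover satisfies the sharp Euclidean isoperimetric inequality.
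\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Guth proved in~\cite{guth2017} that a Riemannian $n$-manifold whose unit balls all have small volume is close to an $(n-1)$-dimensional complex. Papasoglu~\cite{papasoglu2020} found a short proof, and Nabutovsky~\cite{nabutovsky} improved the constants. Balitskiy and Berdnikov~\cite{bb} showed that one cannot replace the volume of the unit balls by their width in this theorem. This paper is about how small the volume has to be.

Throughout, $X$ is a complete connected Riemannian manifold of dimension $n\ge 2$, and $\omega_n$ is the volume of the Euclidean unit $n$-ball. We write
\[
V(x,r)=\vol B(x,r), \qquad V(r)=\sup_{x\in X}V(x,r).
\]

\begin{definition}
The \emph{Urysohn width} $\UW_{d}(X)$ is the infimum of the numbers $D$ such that $X$ maps continuously to a $d$-dimensional simplicial complex with all fibers of diameter at most $D$.
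\end{definition}

Guth's theorem says that $V(R)<\eps_nR^n$ implies $\UW_{n-1}(X)\le R$. The value of $\eps_n$ in~\cite{nabutovsky} is smaller than $\omega_n$ by a factor superexponential in $n$. Gromov predicted that the true threshold is the Euclidean one.

\begin{conjecture}[Gromov~\cite{gromov1986}, see~\cite{guth2011}]
\label{conj:gromov}
If $X$ has infinite filling radius, then $V(R)\ge\omega_nR^n$ for every $R>0$.
\end{conjecture}

The filling radius is bounded above by $\UW_{n-1}$~\cite[Appendix~1]{gromov1983}, so these manifolds have infinite width. The case of the universal cover of a Riemannian torus is known as the \emph{generalized Geroch conjecture}~\cite{guth2010}. That case was proved for $n=2$ by Chodosh and Vikman~\cite{cv}, and in the limit $R\to\infty$ by Burago and Ivanov~\cite{bi}. In the limit $R\to0$ the conjecture becomes an obstruction to positive scalar curvature. This obstruction goes back to~\cite{sy,gl}; for recent work in all dimensions see~\cite{bizhu,openai}.

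Our first result is a version of Guth's theorem with the optimal constant.

\begin{theorem}
\label{thm:width}
For every $n$ and every $\theta<1$ there is $C=C(n,\theta)$ with the following property. If $V(r)\le\theta\,\omega_nr^n$ for all $r\in[1,C]$, then $\UW_{n-1}(X)\le C$.

In particular, if $X$ has infinite $(n-1)$-width, or infinite filling radius, then
\[
\limsup_{R\to\infty}\frac{V(R)}{\omega_nR^n}\ge1.
\]
\end{theorem}

Nothing is assumed about the topology, the curvature or the symmetries of $X$. Euclidean space shows that $\theta=1$ is not allowed.

Our second result concerns a single, arbitrary radius. Recall that $X$ is \emph{hyperspherical} if for every $\eps>0$ it has an $\eps$-Lipschitz map of nonzero degree to the unit $n$-sphere, constant outside a compact set. A closed manifold is \emph{enlargeable} if for every $\eps>0$ some cover of it has such a map. We impose no spin condition. Tori and closed nonpositively curved manifolds are enlargeable, with any metric.

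\begin{theorem}
\label{thm:balls}
Let $X$ be hyperspherical, or the universal cover of a closed enlargeable manifold. Then
\[
V(R)\ge c_n\,\omega_nR^n\quad\text{for every }R>0,
\]
where $c_n>0$ depends only on $n$, and $c_n=1-O\big(n^{-1/2}\log^{3/2}n\big)$.
\end{theorem}

Thus the generalized Geroch conjecture holds up to an absolute constant, and up to a factor $1-o(1)$ in high dimensions. This is a factor in the volume, not in the radius. We do not reach $c_n=1$, so Conjecture~\ref{conj:gromov} at a fixed radius remains open.

The proof in~\cite{cv} depends on the uniformization of surfaces. Our third result is a substitute for uniformization in all dimensions.

\begin{theorem}
\label{thm:conformal}
Let $(M,g)$ be a closed enlargeable $n$-manifold. There is a nonzero function $\rho\ge0$ in $L^{n/(n-1)}(M)$ such that every compactly supported Lipschitz function $u$ on the universal cover $\widetilde M$ satisfies
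\begin{equation}
\label{eq:sobolev}
\int_{\widetilde M}|\nabla u|\,\rho\;d\vol\ \ge\ n\,\omega_n^{1/n}\Big(\int_{\widetilde M}|u\rho|^{\frac n{n-1}}\,d\vol\Big)^{\frac{n-1}n}.
\end{equation}
\end{theorem}

Inequality~\eqref{eq:sobolev} is the sharp Euclidean isoperimetric inequality, in its functional form, for the conformal metric $\rho^{2/(n-1)}g$. As in the theory of extremal length, the conformal factor is only measurable and may vanish somewhere.

\begin{corollary}
\label{cor:monotone}
Let $X$ be the universal cover of a closed enlargeable manifold, and let $0<r<R$. If $V(s)<\omega_ns^n$ for all $s\in[r,R]$, then $V(x,R)/R^n>V(x,r)/r^n$ for some $x$.
\end{corollary}

So the generalized Geroch conjecture holds exactly at every radius near which the ratios $V(x,s)/s^n$ do not increase. For small radii this recovers the fact that enlargeable manifolds carry no metric of positive scalar curvature.

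The three theorems rest on an elementary slicing argument, Lemma~\ref{lem:slicing}. It is modeled on the descent of Schoen and Yau~\cite{sy}, with weights that play the role of the positive Jacobi fields of~\cite{fs}. Such a descent was brought to systolic geometry in~\cite{guth2010b,papasoglu2020}. Our hypersurfaces do not minimize area. They are equilibria of a monotone thresholding rule, similar to the one in~\cite{mbo}, and need no regularity theory. The sharp constant comes from Knothe's triangular transport~\cite{knothe}, as in Gromov's proof of the isoperimetric inequality~\cite[Appendix~I]{ms}.

\section{Bounding gradients from below}
\label{sec:slicing}

Topology enters our arguments only through the following property.

\begin{definition}
\label{def:cube}
We say that $X$ \emph{spans an $L$-cube} if there are a compact set $Q\subset X$ and $1$-Lipschitz functions $f_1,\dots,f_n$ on $X$ such that every continuous map $G:Q\to\R^n$ with $\max_k|G_k-f_k|<L$ has a zero.
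\end{definition}

One can always enlarge $Q$, so we take it to be a finite union of $n$-simplices of a smooth triangulation.

If $X$ has an $\eps$-Lipschitz map of nonzero degree to the unit sphere, equal to the south pole outside a compact set, then $X$ spans an $L$-cube with $L=1/(\eps\sqrt n)$. Indeed, let $Q$ be the preimage of the northern hemisphere, and let $f$ be the projection to the equatorial plane, divided by $\eps$.

\subsection{The slicing lemma}

A \emph{cell} is a triple $(u,q,\gamma)$. Here $u\ge0$ is a smooth function on $X$, $q\ge0$ is a continuous function on $X$, and $\gamma>0$ is a continuous function on the closed unit ball of $\R^n$, with $\int_Xq\le\int\gamma$. The \emph{defect} of the cell is the function
\[
\mathcal D=\max_{|v|\le1}\Big(|v|\,|\nabla u|-n\,u\,\big(q/\gamma(v)\big)^{1/n}\Big)
\]
on $X$. For instance, let $\gamma=1$, let $u$ approximate the indicator function of a domain, and let $q$ approximate a constant on that domain. Then the integral of $\mathcal D$ approximates the isoperimetric deficit of the domain.

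\begin{lemma}
\label{lem:slicing}
Suppose that $X$ spans an $L$-cube, and let $Q$ be as above. For every finite family of cells $(u_i,q_i,\gamma_i)$, with defects $\mathcal D_i$,
\[
\max_Q\sum_i\mathcal D_i\ \ge\ -\frac nL\,\max_Q\sum_iu_i.
\]
\end{lemma}

\begin{proof}
Fix $S>\max_Q\sum u_i$ and put $H=Sf/L$. After an arbitrarily small perturbation, $u_i$ and $q_i$ are positive on $Q$ and $\int_Qq_i<\int\gamma_i$. Next, smooth the $H_k$, and replace the $u_i$ and the $H_k$ by their piecewise linear interpolants on a fine subdivision of $Q$ with simplices of bounded shape. This changes the $u_i$, their gradients and the $H_k$ arbitrarily little in the uniform norm. It also keeps $|\nabla H_k|\le S/L$ up to an arbitrarily small error.

For these new data there is $z_0>0$ such that
\begin{equation}
\label{eq:zero}
\text{the $n$ functions }\ H_k+\sum_iT_{ik}u_i+z_k\ \text{ have a common zero in $Q$}
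\end{equation}
whenever $|T_{ik}|\le1$ and $|z_k|\le z_0$. It suffices to find a point $y$ inside an $n$-simplex, and vectors $T_i=(T_{i1},\dots,T_{in})$ in the unit ball, such that at $y$
\begin{equation}
\label{eq:goal}
n\sum_iu_i\big(q_i/\gamma_i(T_i)\big)^{1/n}\le\sum_i|T_i|\,|\nabla u_i|+\sum_k|\nabla H_k|.
\end{equation}
The lemma then follows by letting the errors tend to zero and $S$ tend to $\max_Q\sum u_i$.

Let $\Gamma_i(t_1,\dots,t_k)$ be the integral of $\gamma_i$ over the slice of the ball where the first $k$ coordinates equal $t_1,\dots,t_k$. For $k=0$ this is $\int\gamma_i$, and for $k=n$ it is the value of $\gamma_i$. We choose the functions
\[
G_k=H_k+\sum_iT_{ik}u_i+z_k
\]
one after another. Let $\Sigma_k$ be the disjoint union of the nonempty convex polytopes $\Delta\cap\{G_1=\dots=G_k=0\}$, where $\Delta$ runs over the $n$-simplices. We will maintain the following properties.
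\begin{itemize}
\item Each of these polytopes has dimension $n-k$ and meets the interior of its simplex.
\item The points $(T_{i1},\dots,T_{ik})$ lie in the open unit ball of $\R^k$.
\item There are positive continuous functions $q_i^{(k)}$ on $\Sigma_k$ with
\begin{equation}
\label{eq:mass}
\int_{\Sigma_k}q_i^{(k)}<\Gamma_i(T_{i1},\dots,T_{ik}).
\end{equation}
\end{itemize}
Integrals and gradients refer to the Riemannian metric. We start with $q_i^{(0)}=q_i$.

\textbf{Step 1: a monotone family of equilibria.} Suppose that $\Sigma_{k-1}$ has been constructed. Put
\[
\Phi_i(t)=\int_{-\infty}^t\Gamma_i(T_{i1},\dots,T_{i,k-1},s)\,ds.
\]
Consider the interval of those $t$ for which $(T_{i1},\dots,T_{i,k-1},t)$ lies in the open unit ball. There $\Phi_i$ has a positive continuous derivative, and it increases from $0$ to $\Gamma_i(T_{i1},\dots,T_{i,k-1})$. By~\eqref{eq:mass}, there is $\eta>0$ such that all the segments $[\eta,\eta+\int q_i^{(k-1)}]$ lie in the corresponding ranges.

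For $z\in(0,z_0)$, consider the following system in the unknowns $t=(t_i)$:
\begin{equation}
\label{eq:fixed}
\Phi_i(t_i)=\eta+\int_{\Sigma_{k-1}\cap\{G_{t,z}>0\}}q_i^{(k-1)},\qquad G_{t,z}=H_k+\sum_jt_ju_j+z.
\end{equation}
Applying $\Phi_i^{-1}$ turns it into the fixed point equation of a self-map of a compact box. This map is nondecreasing in each $t_j$ and in $z$, since $u_j\ge0$. By the Knaster--Tarski theorem it has a least fixed point $t(z)$, namely the infimum of all the points that dominate their images. This description shows that $t(z)$ is nondecreasing in $z$.

\textbf{Step 2: differentiating the family.} We use that a monotone function is differentiable almost everywhere, as in~\cite{struwe}. At each vertex of $\Sigma_{k-1}$, the value of $G_{t(z),z}$ is strictly increasing in $z$. So we can pick $z_k$ such that $t(z)$ is differentiable at $z_k$, and $G_k:=G_{t(z_k),z_k}$ vanishes at no vertex. Put $T_{ik}=t_i(z_k)$ and $\tau_{ik}=t_i'(z_k)\ge0$.

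The first two properties now hold, and $\Sigma_k$ is nonempty by~\eqref{eq:zero}. On $\Sigma_k$, let $h_k>0$ be the length of the gradient of $G_k$ along $\Sigma_{k-1}$, and let $\sigma_k=\sum_j\tau_{jk}u_j$. The integral in~\eqref{eq:fixed} is a $C^1$ function of $(t,z)$ near $(t(z_k),z_k)$. Differentiating~\eqref{eq:fixed} gives
\[
\Gamma_i(T_{i1},\dots,T_{ik})\,\tau_{ik}=\int_{\Sigma_k}q_i^{(k-1)}\,\frac{1+\sigma_k}{h_k}.
\]
Hence $\tau_{ik}>0$, and the functions
\[
q_i^{(k)}=q_i^{(k-1)}\,\frac{\sigma_k}{\tau_{ik}h_k}
\]
satisfy~\eqref{eq:mass}. This completes the induction.

\textbf{Step 3: the final point.} Take a point $y$ of the nonempty finite set $\Sigma_n$. There~\eqref{eq:mass} gives $q_i^{(n)}<\gamma_i(T_i)$. By the inequality of arithmetic and geometric means,
\[
n\big(q_i/\gamma_i(T_i)\big)^{1/n}\le n\prod_k\Big(\frac{\tau_{ik}h_k}{\sigma_k}\Big)^{1/n}\le\sum_k\frac{\tau_{ik}h_k}{\sigma_k}.
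\]
Multiply by $u_i$ and sum over $i$. By the definition of $\sigma_k$, the right-hand side becomes $\sum_kh_k$.

Let $e_k$ be the unit vector in the direction of the gradient of $G_k$ along $\Sigma_{k-1}$ at $y$. It is tangent to $\Sigma_{k-1}$ and normal to $\Sigma_k$, so $e_1,\dots,e_n$ are orthonormal. Therefore
\begin{align*}
\sum_kh_k&=\sum_i\Big\langle\nabla u_i,\sum_kT_{ik}e_k\Big\rangle+\sum_k\langle\nabla H_k,e_k\rangle\\
&\le\sum_i|T_i|\,|\nabla u_i|+\sum_k|\nabla H_k|,
\end{align*}
which proves~\eqref{eq:goal}.
\end{proof}

\subsection{Isoperimetric weights}

By duality, the lemma produces one measure that serves all cells at once.

\begin{proposition}
\label{prop:weight}
Suppose that $X$ spans an $L$-cube, and put $\delta=n/L$. There are compactly supported probability measures $m=\rho\vol$ and $m'$, where $\rho\in L^{n/(n-1)}$, such that
\begin{equation}
\label{eq:weight}
\int\max_{|v|\le\lambda}\Big(|v|\,|\nabla u|-n\,u\,\big(q/\gamma(v)\big)^{1/n}\Big)dm\ \ge\ -\lambda\delta\int u\,dm'.
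\end{equation}
Here $u\ge0$ is any Lipschitz function, $\gamma>0$ is any continuous function on a closed ball $\{|v|\le\lambda\}\subset\R^n$, and $q\ge0$ is any function with $\int q\,d\vol\le\int\gamma$.
\end{proposition}

\begin{proof}
Each cell gives the continuous function $\mathcal D(y)+\delta u(y')$ on $Q\times Q$. By Lemma~\ref{lem:slicing}, the convex cone generated by these functions contains no everywhere negative function. By the Hahn--Banach theorem, some probability measure on $Q\times Q$ gives all of them nonnegative integrals. Its marginals $m,m'$ satisfy~\eqref{eq:weight} for all cells.

Take $u=1$ and $\gamma=1$. We get $n\omega_n^{1/n}\int h\,dm\le\delta\|h\|_{L^n}$ for all continuous $h\ge0$. So $m$ has a density in $L^{n/(n-1)}$. Then~\eqref{eq:weight} extends by approximation to Lipschitz $u$ and integrable $q$. The case of a general $\lambda$ follows by applying the case $\lambda=1$ to $\lambda^n\gamma(\lambda v)$.
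\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conformal}]
Let $\widehat M$ be a cover of $M$ that spans an $L$-cube. Push the measure $m$ of Proposition~\ref{prop:weight} down to $M$. Denote the result, and its lift to $\widetilde M$, by $m_L$.

Let $(u,q,1)$ be a cell on $\widetilde M$ with $u$ and $q$ compactly supported. Take one translate of it for each coset in $\pi_1(\widehat M)\backslash\pi_1(M)$. Turn each translate into a cell on $\widehat M$ by summing $u$ and $q$ over the fibers. The defect of the new cell is at most the fiberwise sum of the defect of the translate. Adding up~\eqref{eq:weight} for these cells, we get
\[
\int_{\widetilde M}\big(|\nabla u|-nuq^{1/n}\big)\,dm_L\ge-C(u)/L.
\]

Let $m_\infty$ be a weak limit point of the probability measures $m_L$ on $M$ as $L\to\infty$. Then
\[
n\omega_n^{1/n}\int uh\,dm_\infty\le\|h\|_{L^n}\int|\nabla u|\,dm_\infty
\]
for all continuous compactly supported $h\ge0$. By duality, $m_\infty=\rho\vol$ with $\rho\in L^{n/(n-1)}$, and~\eqref{eq:sobolev} holds for smooth $u\ge0$. The general case follows by approximating $|u|$.
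\end{proof}

\section{Ball volume estimates}
\label{sec:balls}

In this section $X$ spans an $L$-cube, and $m,m',\rho,\delta$ are as in Proposition~\ref{prop:weight}. Put
\[
W(x,r)=m(B(x,r)),\qquad\overline V(r)=\int V(x,r)\,dm(x)=\int W(x,r)\,d\vol(x).
\]
The last equality is Fubini's theorem. Clearly $\overline V\le V$.

\subsection{Small balls grow fast}

\begin{lemma}
\label{lem:growth}
For $0<r\le R$,
\begin{align}
W(x,r)&\le W(x,R)\exp\Big(-n\int_r^R\Big(\frac{\omega_n}{V(x,s)}\Big)^{1/n}ds\Big)+\delta R\,m'(B(x,R)),\label{eq:growth1}\\
\overline V(r)&\le\overline V(R)\exp\Big(-n\int_r^R\Big(\frac{\omega_n}{V(s)}\Big)^{1/n}ds\Big)+\delta R\,V(R).\label{eq:growth2}
\end{align}
\end{lemma}

\begin{proof}
By the coarea formula, $W(x,\cdot)$ is absolutely continuous. In~\eqref{eq:weight}, take $\lambda=1$ and $\gamma=1$. Let $q$ be $\omega_n/V(x,s)$ times the indicator of $B(x,s)$, and let $u$ be radial cutoffs tending to this indicator. For almost every $s<R$ we get
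\[
\partial_sW(x,s)\ge n\big(\omega_n/V(x,s)\big)^{1/n}\,W(x,s)-\delta\,m'(B(x,R)).
\]
Integrating in $s$ gives~\eqref{eq:growth1}. Integrating~\eqref{eq:growth1} against $d\vol(x)$ gives~\eqref{eq:growth2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Let $m=\rho\vol$ be the periodic measure from Theorem~\ref{thm:conformal}. By~\eqref{eq:sobolev} and H\"older's inequality, \eqref{eq:growth1} holds with $\delta=0$. Define $\overline V$ by integrating over $M$. Its two expressions still agree, by invariance under deck transformations. So~\eqref{eq:growth2} holds with $\delta=0$, and it gives $\overline V(r)<(r/R)^n\,\overline V(R)$.
\end{proof}

\subsection{A truncated Gaussian estimate}

Lemma~\ref{lem:growth} says little on the scales where some balls are large. To cross those scales we use an entropy argument. Fix $\lambda\ge1$, put $a_0=\lambda+2/n$, and fix $a_1>a_0$. Let $w$ be the probability density on $[a_0,a_1]$ proportional to $e^{na}$, and put
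\[
\kappa=\int_{|v|\le\lambda}e^{-n|v|^2/2}\,dv.
\]

\begin{proposition}
\label{prop:gauss}
For $t>0$, the function $N(y)=\int_{B(y,a_1t)}e^{-n\dist(x,y)^2/2t^2}dm(x)$ satisfies
\[
\int\log\frac N\rho\,dm\ \ge\ \log(\kappa t^n)-\frac\lambda2w(a_0)-\lambda t\delta.
\]
\end{proposition}

The proof integrates a logarithmic Sobolev inequality over the scales, in the spirit of~\cite{bgl}. Along the way the centers are reweighted by a continuous form of Sinkhorn's scaling~\cite{sinkhorn}. The Gaussian is cut off at a random radius, like the balls in the partitions of~\cite{ckr}.

Let $K$ be the support of $m$. Given $t>0$ and $\varphi\in C(K)$, put $\mu=e^\varphi m$ and $s=\dist(x,y)/t$. For $x,y\in K$ define
\[
N_a(y)=\int_{\{s\le a\}}e^{-ns^2/2}\,d\mu(x),\qquad
U_y(s)=\int_{\{a\ge s\}}\frac{w(a)}{N_a(y)}\,da,
\]
\[
u_x(y)=e^{-ns^2/2}\,U_y(s),\qquad Z(x)=\int u_x\,dm,\qquad J(t,\varphi)=\iint w(a)\log N_a\,da\,dm.
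\]
All integrals in $a$ are over $[a_0,a_1]$. Note that $\int u_x(y)\,d\mu(x)=1$ for every $y\in K$, and so $\int Z\,d\mu=1$.

Metric spheres have zero volume, so $N_a$ and $Z$ are positive and depend continuously on all the variables. Also, $N_a$ is absolutely continuous in $a$. The substitution $r=at$ shows that $J$ is of class $C^1$. Finally, $\int\log\rho\,dm$ is finite, because $\rho\in L^{n/(n-1)}$ has compact support.

\begin{lemma}
\label{lem:entropy}
For all $t$ and $\varphi$,
\[
t\,\partial_tJ+J+\int Z\log Z\,d\mu\ \ge\ n+\log(\kappa t^n)+\int\log\rho\,dm-\frac\lambda2w(a_0)-\lambda t\delta.
\]
\end{lemma}

\begin{proof}
For $y\in K$ put
\[
E(y)=\int s^2u_x(y)\,d\mu(x),\qquad P(y)=\int w(a)\,\partial_a\log N_a(y)\,da\ge0.
\]
In the first two steps we smooth the cutoff. Let $\chi$ be a smooth nondecreasing approximation of the indicator of $[0,\infty)$. Put $k_a=e^{-ns^2/2}\chi(a-s)$, and use $N_a=\int k_a\,d\mu$ and $u_x=\int w\,k_a/N_a\,da$. These formulas make sense for $y$ in a neighborhood of $K$.

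\textbf{Step 1: the gradients.} We claim that at every $y\in K$
\begin{equation}
\label{eq:column}
\int\max_{|v|\le\lambda}\Big(t|v|\,|\nabla u_x|-\frac n2|v|^2u_x\Big)d\mu(x)\ \le\ \frac n2E+\lambda P+\frac\lambda2w(a_0).
\end{equation}
The integrand equals $-t\langle T_x,\nabla u_x\rangle-\frac n2|T_x|^2u_x$ for a measurable choice of vectors $T_x\in T_yX$ with $|T_x|\le\lambda$. Put $\beta_a=N_a^{-1}\int k_aT_x\,d\mu$.

For almost every $x$, the function $\dist(x,\cdot)$ is smooth near $y$, with unit gradient $\nu_x$. Then $-t\nabla k_a=(nsk_a+\partial_ak_a)\nu_x$. Hence
\begin{equation}
\label{eq:center}
-t\int\Big\langle T_x,\nabla\frac{k_a}{N_a}\Big\rangle d\mu=\frac1{N_a}\int\langle T_x-\beta_a,\nu_x\rangle\,(nsk_a+\partial_ak_a)\,d\mu.
\end{equation}
In the term with $k_a$, use $2s|T_x-\beta_a|\le s^2+|T_x-\beta_a|^2$. In the term with $\partial_ak_a\ge0$, use
\[
|T_x-\beta_a|\le\frac{\lambda^2+|T_x-\beta_a|^2}{2\lambda}\le\lambda-\frac{\langle\beta_a,T_x-\beta_a\rangle}\lambda,
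\]
together with $\partial_a\beta_a=N_a^{-1}\int(T_x-\beta_a)\,\partial_ak_a\,d\mu$. It follows that~\eqref{eq:center} is at most
\[
\frac n2\int\big(s^2+|T_x|^2\big)\frac{k_a}{N_a}\,d\mu-\frac n2|\beta_a|^2+\lambda\,\partial_a\log N_a-\frac{\partial_a|\beta_a|^2}{2\lambda}.
\]
Multiply by $w$ and integrate in $a$. Since $w'=nw$ and $|\beta_a|\le\lambda$, integration by parts bounds the contribution of the last term by
\[
\frac\lambda2w(a_0)+\frac n{2\lambda}\int w|\beta_a|^2\,da.
\]
The second summand is absorbed by the term $-\frac n2|\beta_a|^2$, because $\lambda\ge1$. This proves~\eqref{eq:column}.

\textbf{Step 2: the isoperimetric weight.} Extend $u_x$ to $X$ by multiplying it by a fixed cutoff function that equals $1$ near $K$. Then $\int u_x\,d\mu(x)\le1$ everywhere. Apply~\eqref{eq:weight} to $u_x$, with
\[
\gamma(v)=e^{-n|v|^2/2},\qquad q=\kappa u_x\rho/Z(x).
\]
Multiply by $t$, and use the elementary inequality
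\[
nt\big(q/\gamma(v)\big)^{1/n}\ge n+\log(t^nq)+\frac n2|v|^2.
\]
Integrating against $d\mu(x)$ and using~\eqref{eq:column}, we get
\begin{multline}
\label{eq:lsi}
\int\Big(\frac n2E+\lambda P\Big)dm+\frac\lambda2w(a_0)+\lambda t\delta\\
\ge n+\log(\kappa t^n)+\int\log\rho\,dm+\iint u_x\log u_x\,d\mu\,dm-\int Z\log Z\,d\mu.
\end{multline}
After an integration by parts, $P$ involves no derivative of $N_a$. So we can let $\chi$ tend to the indicator function, and~\eqref{eq:lsi} holds for the sharp cutoff.

\textbf{Step 3: the entropy.} Put $\Omega(s)=\int_{\{a\ge s\}}w\,da$. Then $U_y(s)\ge\Omega(s)/N_{a_1}$ for all $s$, and $\Omega(s)=1$ for $s\le a_0$. For $s\in[a_0,a_1]$ we also have $U_y(s)\le\Omega(s)/N_s$. Using $\Omega\log(1/\Omega)\le1-\Omega$, we obtain
\begin{align*}
-\int u_x\log U_y(s)\,d\mu&\le\log N_{a_1}+\int(1-\Omega(a))\,\partial_a\log N_a\,da\\
&=\int w\log N_a\,da+2\int(1-\Omega(a))\,\partial_a\log N_a\,da.
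\end{align*}
On $[a_0,a_1]$ we have $1-\Omega\le w/n$. Therefore
\[
-\iint u_x\log u_x\,d\mu\,dm\le J+\int\Big(\frac n2E+\frac2nP\Big)dm.
\]
On the other hand,
\[
t\,\partial_tJ=\int\Big(nE+\int a\,w\,\partial_a\log N_a\,da\Big)dm\ge\int(nE+a_0P)\,dm.
\]
Since $a_0=\lambda+2/n$, these two inequalities and~\eqref{eq:lsi} give the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Denote the given scale by $t_1$. If $\varphi$ changes by at most $c$ in the uniform norm, then so does $\log Z$. Hence the differential equation
\[
t\,\frac{d\varphi}{dt}=\log Z,\qquad\varphi(t_1)=0,
\]
has a solution in $C(K)$ on the whole interval $(0,t_1]$. Along this solution put $F(t)=J-\int\varphi\,dm$.

The derivative of $J$ in a direction $\dot\varphi$ is $\int Z\dot\varphi\,d\mu$. So $(tJ)'$ is exactly the left-hand side in Lemma~\ref{lem:entropy}. By Jensen's inequality,
\[
\Big(t\int\varphi\,dm\Big)'=\int\log(e^\varphi Z)\,dm\le\log\int Z\,d\mu=0.
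\]
Consequently, the function $t\,(F(t)-n\log t-c)$ is nondecreasing, where
\[
c=\log\kappa+\int\log\rho\,dm-\frac\lambda2w(a_0)-\lambda t_1\delta.
\]

To control it as $t\to0$, partition $K$ into $O(t^{-n})$ Borel sets $A$ of diameter at most $t$. For $y\in A$ we have $N_a(y)\ge e^{-n/2}\int_Ae^\varphi dm$. By Jensen's inequality on each $A$,
\[
F(t)\ge-\frac n2+\sum_Am(A)\log m(A)\ge n\log t-O(1),
\]
whatever $\varphi$ is. So our nondecreasing function is nonnegative. Thus
\[
\int\log N\,dm\ge J(t_1,0)=F(t_1)\ge n\log t_1+c.\qedhere
\]
\end{proof}

In particular, take $\lambda=1$, $a_1=3$ and $t=1/3$. Then $N(x)\le W(x,1)$, and Jensen's inequality gives
\begin{equation}
\label{eq:crude}
\overline V(1)\ge c(n)>0\qquad\text{whenever }\delta\le1.
\end{equation}

\subsection{Sharp consequences}

\begin{proposition}
\label{prop:window}
For every $\theta<1$ there are $R$ and $L$, depending only on $n$ and $\theta$, such that no complete $n$-manifold with $V(r)\le\theta\omega_nr^n$ for all $r\in[1,R]$ spans an $L$-cube.
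\end{proposition}

\begin{proof}
For such a manifold with $L\ge n$, inequalities~\eqref{eq:crude} and~\eqref{eq:growth2} give
\[
c(n)\le\omega_nR^{\,n-n\theta^{-1/n}}+\frac nL\,\omega_nR^{n+1}.
\]
The first exponent is negative. So this fails if we take first $R$ and then $L$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
By scaling, let $R=1$. Passing to a cover does not decrease $V$. So it suffices to show that every $X$ spanning an $L$-cube satisfies
\begin{equation}
\label{eq:single}
V(1)\ge c_n\omega_n-o(1),
\end{equation}
where $o(1)$ denotes a quantity that depends only on $n$ and $L$ and tends to $0$ as $L\to\infty$. In any fixed dimension this follows from~\eqref{eq:crude}. So assume that $n$ is large, and that $V(1)\le\omega_n$. Put
\[
\eps=\sqrt{2\log n/n}\le\tfrac18,\qquad\lambda=1+\eps,\qquad a_1=1+2\eps,\qquad t=1/a_1.
\]
Then $w(a_0)=n/(e^{n\eps-2}-1)=O(1/n)$. Gaussian concentration gives $\kappa\ge(1-e^{-n\eps^2/2})(2\pi/n)^{n/2}$, where $e^{-n\eps^2/2}=1/n$.

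Let $e(r)=e^{-nr^2/2t^2}$ and
\[
I_0=\int_0^\infty r^n|e'(r)|\,dr=(2\pi/n)^{n/2}\,t^n/\omega_n.
\]
In this notation, Proposition~\ref{prop:gauss} gives
\begin{equation}
\label{eq:lower}
\int\log\frac N\rho\,dm\ge\log(\omega_nI_0)-O(1/n)-o(1).
\end{equation}

We now bound $N(x)=\int_0^\infty W(x,\min\{r,1\})\,|e'(r)|\,dr$ from above. Put
\[
\Theta(x)=\int_{t^2}^1\log\Big(1+\frac{V(x,r)}{\omega_nr^n}\Big)\frac{dr}r,\qquad
\Pi(r)=\begin{cases}r^n,&r\ge t^2,\\ t^{2n}e^{-n(t^2-r)},&r\le t^2.\end{cases}
\]
For $s\le 1$, the rate $n(\omega_n/V(x,s))^{1/n}$ is at least $n$. It is also at least $\frac ns-\frac1s\log\frac{V(x,s)}{\omega_ns^n}$. Use the first bound for $s\le t^2$ and the second for $s\ge t^2$. Then~\eqref{eq:growth1} gives
\[
W(x,\min\{r,1\})\le e^{\Theta(x)}\big(\Pi(r)\,W(x,1)+\delta\,m'(B(x,1))\big).
\]
With $I=\int_0^\infty\Pi\,|e'|\,dr$, Jensen's inequality now yields
\begin{equation}
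\label{eq:upper}
\int\log\frac N\rho\,dm\le\int\Theta\,dm+\log\big((I+\delta)\,V(1)\big).
\end{equation}

It remains to estimate $I$ and $\int\Theta\,dm$. On $[0,t^2]$ the function $e^{nr}e(r)$ increases, and $|e'|\le ne$. So $I\le I_0+nt^{2n}e^{-nt^2/2}$. Also $I_0\ge t^ne(t)=t^ne^{-n/2}$. Since $\log t+(1-t^2)/2\le-(1-t)^2\le-\eps^2$, we get
\[
I\le(1+ne^{-n\eps^2})\,I_0=(1+1/n)\,I_0.
\]

Next, \eqref{eq:growth2} gives $\overline V(r)\le\omega_n(e^{-n(1-r)}+\delta)$ for $r\le1$. On $[t^2,1]$ we have $1-r\le4\eps\le1/2$, and hence $r^{-n}e^{-n(1-r)}\le e^{n(1-r)^2}\le e^{16n\eps^2}$. By Jensen's inequality once more,
\[
\int\Theta\,dm\le8\eps\log\big(1+e^{16n\eps^2}\big)+o(1)=O\big(n^{-1/2}\log^{3/2}n\big)+o(1).
\]
Comparing~\eqref{eq:lower} with~\eqref{eq:upper} proves~\eqref{eq:single}.
\end{proof}

\section{From large width to large cubes}
\label{sec:width}

The examples of~\cite{bb} show that large width need not be visible in any ball. We now show that under a volume bound it can be turned into a large cube. For this we enlarge the metric on a thin set, in a way that hardly affects the volumes of balls.

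\begin{proposition}
\label{prop:reduction}
For all $n$ and all $R,L,\eps>0$ there is $\eps'>0$ with the following property. Suppose that
\[
V(D)\le\eps'D^{n+1}\quad\text{and}\quad\UW_{n-1}(X)>2D
\]
for some $D\ge1/\eps'$. Then $X$ has a complete metric $g'$ that spans an $L$-cube and satisfies $V_{g'}(r)\le V(r)+\eps$ for all $r\le R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Take $R$ and $L$ from Proposition~\ref{prop:window}, applied to $(1+\theta)/2$. Put $\eps=(1-\theta)\omega_n/2$, and take $\eps'$ from Proposition~\ref{prop:reduction}. Let $D=\max\{R,1/\eps',\omega_n/\eps'\}$ and $C=2D$. If $\UW_{n-1}(X)>C$, then the metric $g'$ contradicts Proposition~\ref{prop:window}. The second statement of the theorem follows from the first by scaling.
\end{proof}

\subsection{Thick walls}

Write $\mathcal N_\ell(A)$ for the open $\ell$-neighborhood of $A$. Call a Borel set $Y$ \emph{$(r,v)$-small} if $\vol(Y\cap B(x,r))\le v$ for every $x$. The next lemma is a version of Papasoglu's argument~\cite{papasoglu2020,papasoglu2023}.

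\begin{lemma}
\label{lem:walls}
Let $Y$ be $(r,v)$-small, and let $0<\ell\le4^{-n}r/100$. There are Borel sets $A_0,\dots,A_n\subset X$ such that
\begin{enumerate}
\item every component of every $\mathcal N_{2\ell}(A_k)$ has diameter at most $2r$;
\item the set $Y\setminus\bigcup_kA_k$ is $\big(4^{-n-1}r,\ C_n(\ell/r)^{n+1}v\big)$-small.
\end{enumerate}
Here $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
Assuming only $\ell\le r/100$, we construct one set $A$ that satisfies (1) and for which $Y\setminus A$ is $(r/4,10v\ell/r)$-small. The lemma follows by doing this $n+1$ times.

Take a maximal $r/4$-separated set $\{x_i\}$. By the pigeonhole principle, there are radii $s_i\in[r/2,r-4\ell]$ such that the balls $B_i^-=B(x_i,s_i)$ and $B_i^+=B(x_i,s_i+4\ell)$ satisfy
\[
\vol\big(Y\cap B_i^+\setminus B_i^-\big)\le10v\ell/r.
\]
A linear order on a set of indices determines the set
\[
A=\bigcup_i\Big(B_i^-\setminus\bigcup_{j<i}B_j^+\Big).
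\]
Its pieces are at least $4\ell$ apart, so (1) holds. Moving $i$ to the front of the order replaces $A$ by $(A\setminus B_i^+)\cup B_i^-$.

For a finite set of indices, choose the order that minimizes the volume of $(Y\setminus A)\cap\bigcup_i B_i^+$. Then
\[
\vol\big((Y\setminus A)\cap B_i^+\big)\le10v\ell/r
\]
for each of these indices. Exhaust the set of all indices by finite sets, and pass to a subsequence along which the relative order of every pair stabilizes. The balls form a locally finite family, so the limiting order satisfies the same inequality for all $i$. Finally, every ball of radius $r/4$ lies in some $B_i^+$.
\end{proof}

\subsection{Blowing up the remainder}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Fix $\eta=\eta(n)\le4^{-n}/200$ with $C_n(2\eta)^{n+1}\le\eta^n/2$. Put
\[
\ell=\max\{20L,4R\},\qquad\ell_j=\eta^j\ell,\qquad r_0=D,\qquad r_j=\ell_{j-1}/2\quad(j\ge1).
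\]
Put also $v_0=V(D)$ and $v_{j+1}=C_n(\ell_j/r_j)^{n+1}v_j$. If $\eps'$ is small enough, then $\ell\le4^{-n}D/100$ and
\begin{equation}
\label{eq:tiny}
\eta^{-jn}v_j\le2^{-j}\eps\qquad\text{for all }j\ge1.
\end{equation}

\textbf{Step 1: a coloring at many scales.} We construct closed sets $X=Y_0\supset Y_1\supset\cdots$ such that $Y_j^+=\mathcal N_{r_j}(Y_j)$ is $(r_j,v_j)$-small. Given $Y_j$, apply Lemma~\ref{lem:walls} to $Y_j^+$, with the parameters $r_j$ and $\ell_j$. This gives sets $A_{0j},\dots,A_{nj}$. Let $Y_{j+1}$ consist of the points of $Y_j$ at distance at least $\ell_j/2$ from all of them. Then $Y_{j+1}^+\subset Y_j^+\setminus\bigcup_kA_{kj}$, so this set is $(r_{j+1},v_{j+1})$-small.

If $y\in Y_j$, then $V(y,r_j)\le v_j$, and $v_j/r_j^n\to0$ by~\eqref{eq:tiny}. Hence every bounded set meets only finitely many of the $Y_j^+$.

Now replace $A_{kj}$ by $A_{kj}\cap\mathcal N_{\ell_j}(Y_j)$, and put
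\[
\phi_k=\sup_j\big(1-\dist(\cdot,A_{kj})/\ell_j\big)_+,\qquad k=0,\dots,n.
\]
Every point lies in some $Y_j\setminus Y_{j+1}$, so $\max_k\phi_k\ge1/2$ everywhere.

We claim that the components of $\{\phi_k>0\}$ have diameter at most $2D$. The argument is that of the union theorem in~\cite{bd}. Every path in $\{\phi_k>0\}$ lies in finitely many of the sets $\mathcal N_{\ell_i}(A_{ki})$, say those with $i\le i_0$. We show by downward induction on $j$ that a path in $\bigcup_{j\le i\le i_0}\mathcal N_{\ell_i}(A_{ki})$ has diameter at most $2r_j$.

Its subpaths that lie in the sets with $i>j$ have diameter at most $2r_{j+1}=\ell_j$. So either the whole path has diameter at most $\ell_j$, or it lies in $\mathcal N_{2\ell_j}(A_{kj})$. In the second case Lemma~\ref{lem:walls}(1) applies. This proves the claim.

\textbf{Step 2: the new metric.} Choose a smooth function $\Lambda\ge1$ such that, for all $j\ge0$,
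\[
\Lambda\ge\eta^{-j}\ \text{ on }\mathcal N_{r_j/2}(Y_j),\qquad\Lambda\le\eta^{-j}\ \text{ outside }Y_{j+1}^+.
\]
Let $g'$ be the original metric multiplied by $\Lambda^2$. It is complete. The $j$-th term in the definition of $\phi_k$ vanishes outside $\mathcal N_{2\ell_j}(Y_j)\subset\mathcal N_{r_j/2}(Y_j)$. Hence the $\phi_k$ are $(1/\ell)$-Lipschitz with respect to $g'$.

Let $B'$ be a $g'$-ball of radius $r\le R$. It lies in a ball of radius $r$ of the original metric. So its part outside $Y_1^+$, where $\Lambda=1$, has volume at most $V(r)$.

Suppose that $B'$ meets $Y_1^+$. Let $j$ be the largest index such that $B'$ meets $Y_j^+$, and pick $y\in B'\cap Y_j^+$. The ball $B(y,r_j)$ lies in $\mathcal N_{r_{j-1}/2}(Y_{j-1})$, where $\Lambda\ge\eta^{1-j}$. Since $\eta^{1-j}r_j=\ell/2\ge2R$, we get $B'\subset B(y,r_j)\subset Y_{j-1}^+$. The $g'$-volume of $B'\cap Y_j^+$ is therefore at most $\eta^{-jn}v_j$. If $j\ge2$, the rest of $B'$ has $g'$-volume at most $\eta^{-(j-1)n}v_{j-1}$. By~\eqref{eq:tiny}, $V_{g'}(r)\le V(r)+\eps$.

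\textbf{Step 3: the cube.} Suppose that $(X,g')$ does not span an $L$-cube. Consider the closed set $E=\{\min_k\phi_k\ge1/4\}$. Its intersections with the components of $\{\phi_0>0\}$ are compact, and open in $E$. On each of them, apply our assumption to the functions $\ell(\phi_k-\phi_0)/2$, $1\le k\le n$, which are $1$-Lipschitz for $g'$.

We obtain continuous functions $\psi_0=\phi_0,\psi_1,\dots,\psi_n$ on $E$ that are nowhere all equal and satisfy
\[
|\psi_k-\phi_k|\le2L/\ell\le1/10.
\]
Extend them to $X$, keeping this bound. They are not all equal outside $E$ either, since there $\min_k\phi_k<1/4$ and $\max_k\phi_k\ge1/2$.

The open sets
\[
O_k=\{\psi_k>\min_i\psi_i\}\cap\{\phi_k>0\},\qquad k=0,\dots,n,
\]
cover $X$: at a given point, take $k$ with the largest $\psi_k$. No point lies in all $n+1$ of them. So their components form an open cover of multiplicity at most $n$, by sets of diameter at most $2D$ in the original metric. The map to the nerve of this cover shows that $\UW_{n-1}(X)\le2D$, a contradiction.
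\end{proof}

\begin{remark}
\label{rem:growth}
Proposition~\ref{prop:reduction} and~\eqref{eq:single} show that the conclusion of Theorem~\ref{thm:balls} also holds for every $X$ of infinite $(n-1)$-width with $\liminf_{D\to\infty}V(D)/D^{n+1}=0$.
\end{remark}

\section{Open problems}

\begin{question}
Does~\eqref{eq:sobolev} imply that $V(R)\ge\omega_nR^n$ for the original metric on $\widetilde M$? By Theorem~\ref{thm:conformal}, this would prove the generalized Geroch conjecture. The answer is positive when $\rho$ is constant.
\end{question}

\begin{question}
Can the growth assumption in Remark~\ref{rem:growth} be dropped? In particular, does Theorem~\ref{thm:balls} hold for the universal cover of every closed aspherical manifold?
\end{question}

\begin{question}
Can the function $\rho$ in Theorem~\ref{thm:conformal} be chosen smooth and positive?
\end{question}

\end{document}
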